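\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The core of an elastic sheet]{The size of the core in indented and confined elastic sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{74K20, 74B20}
\keywords{d-cones, stress focusing, nonlinear elasticity, calculus of variations}

\begin{abstract}
When a sheet of thickness $h$ is pushed into a ring, its curvature gathers in a small core. Experiments and simulations suggest that the radius of the core scales like $h^{1/3}$, while a formal balance of energies gives $h$. Here we prove, with no ansatz and no clamping, that the second exponent is correct in the thin limit. Every indented or confined sheet of energy $h^{2-o(1)}$ has a core of radius at most $h^{1-o(1)}$. For the minimizers of the indentation problem, the $L^p$ norms of the curvature equal $h^{2/p-1}$ up to powers of $|\log h|$, for all $2<p<\infty$. We also obtain the lower bound for all equilibria of the F\"oppl-von K\'arm\'an plate, in terms of the pushing force, and for the strain in three-dimensional nonlinear elasticity.
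\end{abstract}

\maketitle

\section{Introduction}

A sheet of paper that has been pressed into a cup, or crushed in the hand, is left with a few sharp scars while the rest of it recovers. A gentle constraint at the scale of the whole sheet has thus produced large strains in very small regions. This is known as \emph{stress focusing} \cite{Witten}, and its origin is geometric. A thin sheet bends much more easily than it stretches, but a smooth unstretched sheet is ruled by straight lines, which the constraint may not allow. The simplest instance is the developable cone, or \emph{d-cone}, formed by a disc whose center is pushed through a ring \cite{BP,CM98,CM05}.

The outer shape of the d-cone is well described by an inextensible theory \cite{CM05,FM}. The size of its core, where that theory fails, has remained in question. The law $h^{1/3}R^{2/3}$, in terms of the thickness $h$ and the radius $R$ of the ring, was proposed in \cite{CCMM} and supported by the simulations in \cite{LW}. Its dependence on the distant ring is at odds with the balance of bending and stretching in a rounded cone, which gives a radius of order $h$. The discrepancy is discussed as an unresolved problem in \cite{LW,Witten,MO,Mowitz}.

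Rigorous results were first obtained for sheets held, at the center and along the edge, in the position of a given cone. The energy then scales like $h^2|\log h|$ \cite{BKN,MO}. The radial fibers are taut, and this ties the sheet to the prescribed cone down to the radius $h|\log h|$ \cite{MO}. Other conical boundary conditions are studied in \cite{Olb,CD}. For a sheet with a free edge, pushed into a cylinder or confined to a ball, logarithmic lower bounds on the energy were proved recently in \cite{Log}; see \cite{CoMa,Sharp} for further work on confinement. The value of the total energy does not by itself determine a core. For instance, a curvature of size $|\log h|^{1/2}$ spread over the whole sheet costs as much as a cone.

\medskip

Here, we determine the scale of the core for sheets with a free edge. We show that if an indented or confined sheet has energy $h^{2-o(1)}$, then its deformation gradient varies by at least $h^{o(1)}$ across some disc of radius $h^{1-o(1)}$. For equilibria we prove the converse bound on the curvature. It follows that the core radius of the minimizers is $h$, up to logarithmic factors, so that the exponent $1/3$ cannot persist as $h\to0$. The deformation is not assumed to be close to a cone.

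Three known devices enter the proof. The first is the commutator estimate of \cite{CET}, applied to induced metrics in \cite{CDS}. The second is the degree formula for the Gauss curvature, used in \cite{CDS} and, for thin sheets, in \cite{Olb}. The third is the addition of a small infinitesimal rotation to a gradient field, due to Kirchheim \cite{Kir} and used by Pakzad \cite{Pak} for exact isometries. We combine them in an induction which follows an approximate level set of the gradient from the scale of the thickness to the scale of the sheet. The total loss is only polynomial in the energy and in the number of scales.

\medskip

In Section 2 we introduce the constraints and define the core radius. Section 3 contains the main estimate, valid for arbitrary deformations of a nonlinear plate. In Section 4 we state its counterpart for the von K\'arm\'an plate, where the hypothesis concerns only the applied force. Section 5 gives the upper bound on the curvature of equilibria, and Section 6 treats three-dimensional sheets. In Section 7 we deduce the scaling law for minimizers, and in Section 8 we discuss its scope. The main estimate is proved in the Appendices.

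\section{Preliminaries and the core radius}

We write $B(x,\ell)$ for an open disc in $\R^2$ and $B_\ell=B(0,\ell)$. The mid-plate is $\Omega=B_1$. Throughout, $0<h<1/3$ and:
$$L=|\log h|\geq 1.$$
As in \cite{BKN,MO}, the energy per unit thickness of $y\in W^{2,2}(\Omega,\R^3)$ is:
\begin{equation}\label{energy}
E_h(y)=\int_\Omega |G|^2+h^2|\nabla^2y|^2\,\mathrm dx,\qquad G=(\nabla y)^T\nabla y-\Id .
\end{equation}
The admissible class $\mathcal A$ will be one of the following two closed convex sets.

\medskip

{\bf Case 1. Indentation.} Given $0<\delta<R<1$, the material circle $\partial B_R$ is supported from below, and the center is pushed down by at least $\delta$:
$$\mathcal A_{ind}=\big\{y\in W^{2,2}(\Omega,\R^3);~ y_3(0)\leq-\delta,~~ y_3\geq0 \mbox{ on }\partial B_R\big\}.$$

{\bf Case 2. Confinement.} Given $0<r<1$, the sheet lies in a ball of radius $r$:
$$\mathcal A_{con}=\big\{y\in W^{2,2}(\Omega,\R^3);~ |y|\leq r \mbox{ in }\Omega\big\}.$$
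In this case we set $R=(1+r)/2$ and $\delta=(R^2-r^2)/2$.

\medskip

In both cases we put $d=(1-R)/4$ and $\Omega'=B_{R+3d}$. The positive constants $c,C$ depend only on $R$ and $\delta$, while $C_p$ may also depend on $p$.

The mean oscillation of a field $F$ on a disc $D$ is:
$$\osc(F,D)=\Big(\fint_D\Big|F-\fint_DF\Big|^2\Big)^{1/2}.$$
If $D$ has radius $\ell$, then the Poincar\'e and H\"older inequalities give:
\begin{equation}\label{poin}
\osc(\nabla y,D)\leq C\|\nabla^2y\|_{L^2(D)}\leq C\ell^{1-2/p}\|\nabla^2y\|_{L^p(D)}\qquad\forall p\in[2,\infty].
\end{equation}
We measure the core by the following lengths, which presuppose nothing about its shape or position:
\begin{equation}\label{core}
\mathcal R_p(y)=\|\nabla^2y\|_{L^p(\Omega')}^{-p/(p-2)}\quad\mbox{for } 2<p<\infty,\qquad \mathcal R_\infty(y)=\|\nabla^2y\|^{-1}_{L^\infty(\Omega')}.
\end{equation}
For a non-flat cone rounded at the radius $\varrho\ll1$, each $\mathcal R_p$ is comparable to $\varrho$. For a crescent-shaped ridge of length $\varrho$, width $b\leq\varrho$ and angle of order one, $\mathcal R_p^{p-2}$ is comparable to $b^{p-1}/\varrho$. The family (\ref{core}) thus detects both dimensions of such a ridge.

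\section{The core of a nonlinear plate: arbitrary deformations}

Our main estimate requires only admissibility and a bound on the energy.

\begin{theorem}\label{main}
There exists $c_0\in(0,d]$ with the following property. Assume that $y\in\mathcal A$ satisfies $E_h(y)\leq K^2h^2$, where $K\geq1$, and let:
$$\theta=c_0K^{-9}L^{-5}.$$
Then:
\begin{itemize}
\item[(i)] For every $\ell$ with $h/\theta\leq\ell\leq c_0/K$, there is a disc $D\subset\Omega'$ of radius $\ell$ such that $\osc(\nabla y,D)>\theta$.
\item[(ii)] If $h\leq c_0\theta/K$, then:
$$\|\nabla^2y\|_{L^p(\Omega')}\geq c\,\theta^2h^{2/p-1}\qquad\forall p\in[2,\infty].$$
\end{itemize}
The same holds if $y$ is defined, and its energy is computed, only on $\Omega'$.
\end{theorem}

Assertion (i) is proved in Appendix B. Assertion (ii) follows from (i) and (\ref{poin}) with $\ell=h/\theta$.

One consequence is that a core wider than $h$ by a power of $h$ raises the energy by a power of $h$.

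\begin{corollary}\label{cor}
Let $0\leq a<1$. For all sufficiently small $h$, every $y\in\mathcal A$ with $\mathcal R_\infty(y)\geq h^a$ satisfies:
$$E_h(y)\geq c\,h^{2-(1-a)/9}L^{-10/9}.$$
\end{corollary}
\begin{proof}
Let $K^2=\max\{1,h^{-2}E_h(y)\}$. If $h\leq c_0\theta/K$, then Theorem \ref{main} (ii) gives $\theta^2\leq Ch^{1-a}$, that is, $K^2\geq ch^{-(1-a)/9}L^{-10/9}$. Otherwise $K^2\geq ch^{-1/5}L^{-1}$, which is stronger. In both cases $K>1$ for small $h$, so $E_h(y)=K^2h^2$.
\end{proof}

\begin{remark}
By separation of convex sets, any $y$ for which $y(0)$ is at distance at least $\delta$ from the convex hull of $y(\partial B_R)$ belongs to $\mathcal A_{ind}$ after a rigid motion. Theorem \ref{main} therefore applies to any description of the contact with the ring that enforces this property.
\end{remark}

\begin{remark}\label{idea}
The two constraints are treated together for the following reason. If $y$ is a smooth isometry, then each of the functions:
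$$f=y_3,\qquad f=\tfrac12\big(|x|^2-|y|^2\big)$$
solves $\det\nabla^2f=0$. These are the two classical forms of Darboux's equation. Hence the image of $\nabla f$ has zero area. On the other hand, the constraint gives $f\geq f(0)+\delta$ on $\partial B_R$, which forces this image to contain a disc. We shall show that the contradiction survives for approximate isometries, unless $\nabla y$ oscillates at the scale $\ell$.
\end{remark}

\section{The von K\'arm\'an plate and the pushing force}

For shallow indentations, the energy of the in-plane displacement $w\in W^{1,2}(\Omega,\R^2)$ and the deflection $v\in W^{2,2}(\Omega,\R)$ is:
$$\mathcal I_h(w,v)=\int_\Omega\Big|\mathrm{sym}\nabla w+\frac12\nabla v\otimes\nabla v\Big|^2+h^2|\nabla^2v|^2\,\mathrm dx .$$
We impose $v\geq0$ on $\partial B_R$. The pair $(w,v)$ is an \emph{equilibrium under the force} $F$ if the first variation of $\mathcal I_h(w,v)+Fv(0)$ is nonnegative in all admissible directions. No stability is required. In this section the constants depend only on $R$.

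\begin{theorem}\label{vk}
There exists $c_0>0$ with the following property. Let $(w,v)$ be an equilibrium under the force $F$, with $\delta=-v(0)>3h$. Define:
$$K^2=\max\Big\{1,\frac{F}{h^2\delta}\Big\},\qquad\theta=c_0K^{-9}\Big(\log\frac\delta h\Big)^{-5}.$$
If $h/\delta\leq c_0\theta/K$, then:
\begin{itemize}
\item[(i)] There is a disc $D\subset\Omega'$ of radius $h/(\theta\delta)$ such that $\osc(\nabla v,D)>\theta\delta$.
\item[(ii)] $\|\nabla^2v\|_{L^p(\Omega')}\geq c\,\theta^2\delta\,(h/\delta)^{2/p-1}$ for all $p\in[2,\infty]$.
\end{itemize}
\end{theorem}

The proof is given in Appendix B.

\begin{remark}
In our units, the force predicted by the conical theory \cite{CM05} is $h^2\delta$ times a logarithm. By Theorem \ref{vk}, every branch of equilibria that obeys this force law has a core no larger than $h/\delta$, up to powers of $\log(\delta/h)$. This includes the metastable branches which an experiment may follow.
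\end{remark}

\section{The Euler-Lagrange equations and the curvature of equilibria}

We return to (\ref{energy}), whose first variation is:
$$DE_h(y)[\phi]=\int_\Omega4(\nabla y\,G):\nabla\phi+2h^2\nabla^2y:\nabla^2\phi\,\mathrm dx .$$
We call $y\in\mathcal A$ an \emph{equilibrium} if $DE_h(y)[\tilde y-y]\geq0$ for all $\tilde y\in\mathcal A$. Since $\mathcal A$ is convex, all local minimizers are equilibria. The next result shows that the power of $h$ in Theorem \ref{main} (ii) is attained.

\begin{theorem}\label{upper}
Let $y\in\mathcal A$ be an equilibrium with $E_h(y)\leq K^2h^2\leq1$, where $K\geq1$ and $h\leq d/2$. Then:
$$\|\nabla^2y\|_{L^p(\Omega')}\leq C_pK^2h^{2/p-1}\qquad\forall p\in[2,\infty).$$
\end{theorem}
\begin{proof}
{\bf 1.} Let $\xi=(2|x|^2/R^2-1)e_3$ in Case 1, and $\xi=-y/r$ in Case 2. We have $\|G\|_{L^2}\leq Kh\leq1$, $\|\nabla y\|_{L^2}\leq C$ and $(\nabla y\,G):\nabla y=G:(G+\Id)$. Hence $|DE_h(y)[\xi]|\leq CKh$ in both cases.

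For every $\phi\in\mathcal C_c^\infty(\Omega,\R^3)$ and small $t>0$, the maps $y+t(\pm\phi+\|\phi\|_{L^\infty}\xi)$ belong to $\mathcal A$. Therefore $|DE_h(y)[\phi]|\leq CKh\|\phi\|_{L^\infty}$. This means that, for some vector measure $\mu$:
\begin{equation}\label{EL}
h^2\Delta^2y=\dv S+\mu,\qquad S=2\nabla y\,G,\qquad|\mu|(\Omega)\leq CKh .
\end{equation}

{\bf 2.} Let $\zeta=(|\nabla y|-2)_+$. Since $|\nabla y|^2=2+\mathrm{tr}\,G$, we have $\zeta^2\leq\sqrt2|G|$. The embedding $W^{1,1}\subset L^2$ then gives:
$$\|\zeta^3\|_{L^2}\leq C\|\zeta\|_{L^4}^2\|\zeta\|_{W^{1,2}}\leq CK^2h .$$
Considering separately the sets where $\zeta\leq1$ and $\zeta>1$, we see that $|S|\leq C(|G|+\zeta^3)$. Thus $\|S\|_{L^2(\Omega)}\leq CK^2h$.

\medskip

{\bf 3.} If $\Delta^2\hat y=\dv\hat S+\hat\mu$ in $B_2$, then:
\begin{equation}\label{int}
\|\nabla^2\hat y\|_{L^p(B_1)}\leq C_p\big(\|\nabla^2\hat y\|_{L^2(B_2)}+\|\hat S\|_{L^2(B_2)}+|\hat\mu|(B_2)\big).
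\end{equation}
Indeed, extend $\hat S$ and $\hat\mu$ by zero, and let $\Phi=\frac1{8\pi}|x|^2\log|x|$. We have $|\nabla^2\Phi|\leq C(1+|\log|x||)$ and $|\nabla^3\Phi|\leq C/|x|$. Young's inequality bounds the Hessian of $\Phi*(\dv\hat S+\hat\mu)$ in $L^p(B_2)$ by the last two terms in (\ref{int}). The difference between $\hat y$ and this potential is biharmonic in $B_2$, so interior estimates yield (\ref{int}).

Cover $\Omega'$ by discs $B(x_i,h)$ with $x_i\in\Omega'$, such that the discs $D_i=B(x_i,2h)\subset\Omega$ have bounded overlap. By (\ref{EL}) and (\ref{int}) applied to $\hat y(x)=y(x_i+hx)/h$:
$$h^{1-2/p}\|\nabla^2y\|_{L^p(B(x_i,h))}\leq C_p\Big(\|\nabla^2y\|_{L^2(D_i)}+\frac1h\|S\|_{L^2(D_i)}+\frac1h|\mu|(D_i)\Big).$$
The $\ell^2$ norm in $i$ of the right hand side is at most $C_pK^2$. Since $p\geq2$, so is its $\ell^p$ norm.
\end{proof}

\section{The strain in a three-dimensional sheet}

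A curvature of order $1/h$ corresponds to strains of order one in the material, so it is natural to ask for a statement that does not rely on a plate theory. Let $\Omega^h=\Omega\times(-h/2,h/2)$ and:
$$I^h(u)=\frac1h\int_{\Omega^h}\dist^2(\nabla u,SO(3)),\qquad u\in W^{1,2}(\Omega^h,\R^3).$$
Up to a constant, $I^h$ bounds from below the energy of every density satisfying $W\geq c\,\dist^2(\cdot,SO(3))$. We call $u(x,x_3)$ \emph{indented} if $u_3\leq-\delta$ for $|x|<h$ and $u_3\geq0$ for $\big||x|-R\big|<h$. We call it \emph{confined} if $|u|\leq r$ in $\Omega^h$.

\begin{theorem}\label{3d}
There exists $c_1>0$ with the following property. Let $u$ be indented or confined, with $I^h(u)\leq K^2h^2$ and $K\geq1$. Let $\theta=c_1K^{-9}L^{-5}$ and assume that $h\leq c_1\theta/K$. Then, for some cylinder $\mathcal C_x=B(x,h)\times(-h/2,h/2)$ with $x\in\Omega'$:
$$\epsilon(x):=\Big(\fint_{\mathcal C_x}\dist^2(\nabla u,SO(3))\Big)^{1/2}\geq\theta^2 .$$
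\end{theorem}
\begin{proof}
We take $c_1\leq d$, so that $\mathcal C_x\subset\Omega^h$, and we may assume that $\epsilon\leq1$ in $\Omega'$. The geometric rigidity theorem \cite[Theorem 3.1]{FJM} states that on a bounded Lipschitz domain there is $Q\in SO(3)$ with $\|\nabla u-Q\|_{L^2}\leq C\|\dist(\nabla u,SO(3))\|_{L^2}$, where $C$ is invariant under translations and dilations of the domain. It provides rotations $Q_x$ such that $\fint_{\mathcal C_x}|\nabla u-Q_x|\leq C\epsilon(x)$.

Let $y$ be the mollification, at radius $h$, of the average of $u$ across the thickness. Then $y$ satisfies the corresponding constraint of Section 2 on $\Omega'$, and:
$$|\nabla y(x)-Q_x(e_1|e_2)|+h|\nabla^2y(x)|\leq C\epsilon(x)\qquad\forall x\in\Omega'.$$
In particular $|G|\leq C\epsilon$. By Fubini's theorem $\int_{\Omega'}\epsilon^2\leq K^2h^2$, so the energy (\ref{energy}) of $y$ on $\Omega'$ is at most $(CK)^2h^2$. For small $c_1$, Theorem \ref{main} (ii) applies with $CK$ in place of $K$ and $p=\infty$. It gives $\sup\epsilon\geq cK^{-18}L^{-10}$, with $c$ independent of $c_1$. It remains to take $c_1^2<c$.
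\end{proof}

\section{The energy scaling and the core of the minimizers}

We can now answer the question raised in the Introduction.

\begin{theorem}\label{law}
Let $\mathcal A=\mathcal A_{ind}$, or let $\mathcal A=\mathcal A_{con}$ with $r>1/2$. Then $E_h$ has minimizers in $\mathcal A$. For all small $h$ and all $2<p<\infty$, every minimizer $y^h$ satisfies:
\begin{equation}\label{two}
c\,|\log h|^{-19}\leq h^{1-2/p}\|\nabla^2y^h\|_{L^p(\Omega')}\leq C_p|\log h|.
\end{equation}
The lower bound also holds for $p=\infty$. In particular:
\begin{equation}\label{exp}
\lim_{h\to0}\frac{\log\mathcal R_p(y^h)}{\log h}=1\qquad\forall p\in(2,\infty).
\end{equation}
Moreover, (\ref{exp}) holds for every family of equilibria with $E_h(y^h)\leq h^{2-o(1)}$, in $\mathcal A_{ind}$ or in $\mathcal A_{con}$ with any $r\in(0,1)$.
\end{theorem}
\begin{proof}
After a translation parallel to the ring in Case 1, minimizing sequences are bounded in $W^{2,2}$. Existence follows from the compact embeddings of $W^{2,2}$ into $W^{1,4}$ and $\mathcal C^0(\bar\Omega)$.

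To bound the minimum we use the rounded cone of \cite[Lemma 1]{MO}, over a multiply covered circle as in \cite{Log}. In polar coordinates $(\varrho,t)$ let:
$$y=h\psi(\varrho/h)\gamma(t)-be_3,\qquad\gamma(t)=\Big(\frac{\cos Nt}N,\frac{\sin Nt}N,\sqrt{1-N^{-2}}\Big).$$
Here $\psi$ is smooth, vanishes near $0$, and satisfies $0\leq\psi(s)\leq s$, with $\psi(s)=s$ for $s\geq1$. In Case 1 we take $b=\delta$ and fix the integer $N$ so that $R\gamma_3\geq\delta$. In Case 2 we take $b=1/2$, so that $|y|^2\leq\frac14+1-\gamma_3\leq r^2$ for a fixed large $N$. Thus $y\in\mathcal A$ for small $h$.

Outside $B_h$ we have $G=0$ and $|\nabla^2y|\leq C/\varrho$. Inside $B_h$ we have $|G|+h|\nabla^2y|\leq C$. Hence $\min_{\mathcal A}E_h\leq Ch^2L$, and Theorems \ref{main} and \ref{upper} with $K^2=CL$ give (\ref{two}). The same theorems with $K=h^{-o(1)}$ give the last assertion.
\end{proof}

\section{Discussion}

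We have shown that a sheet which is indented or confined at nearly the bending energy must focus its curvature down to the scale of its thickness. By (\ref{exp}), the dominant singularity of a minimizer is neither a cone rounded at the radius $h^{1/3}$, nor a crescent of that length with an angle of order one. In three dimensions, if $I^h(u)\leq Ch^2L$, then the root mean square strain is at most $ChL^{1/2}$, while the largest strain is at least $cL^{-19}$.

These results determine the exponent of $h$, and they leave the finer structure open. We have not optimized the powers of the logarithm, and we do not know whether they can be removed for minimizers. They are too large to say anything about the limited range of thicknesses reached in experiments, so the origin of the apparent exponent $1/3$ in that range is not explained here. We also do not determine the number or the position of the cores, nor do we claim that a minimizer is close to a single cone.

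\bigskip

\begin{center}
{\bf\Large Appendices}
\end{center}

We first prove that a function whose Hessian determinant is small in a weak norm has a gradient image of small area. We then apply this to the functions in Remark \ref{idea}, built from a mollification of the deformation.

\appendix

\section{The gradient image of an almost degenerate function}

Let $U=B_{R+2d}$. Let $f,Y:\bar U\to\R$ and $Z:\bar U\to\R^2$ be smooth. We assume that, for some $A\geq1$, $\eta>0$ and $0<\ell\leq d$:
\begin{equation}\label{hyp}
\begin{gathered}
\det\nabla^2f=\dv Z+Y,\qquad\|Z\|_{L^2(U)}\leq\eta,\qquad\|Y\|_{L^1(U)}\leq\eta A,\\
\|\nabla^2f\|_{L^2(U)}\leq A,\qquad\ell\,\|\nabla^2f\|_{L^\infty(U)}\leq\eta .
\end{gathered}
\end{equation}
Given $q\in\R^2$ and $\sigma\geq0$, we write:
$$\Sigma(\sigma)=\{x\in\bar U;~|\nabla f(x)-q|\leq\sigma\}.$$
The first lemma says that such a set cannot end inside a disc in which it has substantial area.

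\begin{lemma}\label{deg}
Let $0<s\leq1$ and let $D=B(x_0,\tau)\subset U$. If $\partial D$ does not meet $\Sigma(\sigma+3s)$, then:
$$|\Sigma(\sigma)\cap D|\leq28\,\eta As^{-3}\tau^2 .$$
\end{lemma}
\begin{proof}
Let $t=s/(2\tau)$ and $V(x)=\nabla f(x)-q+t(x-x_0)^\perp$. In $D$ we have:
$$|V-(\nabla f-q)|\leq s/2,\qquad\det\nabla V=\det\nabla^2f+t^2,\qquad\|\nabla V\|_{L^2(D)}\leq3A .$$
Take $\varphi\in\mathcal C_c^\infty(B_{\sigma+2s},[0,1])$ with $\varphi=1$ on $B_{\sigma+s}$ and $|\nabla\varphi|\leq2/s$. Then $\varphi(V)=1$ on $\Sigma(\sigma)\cap D$.

Since $|V|>\sigma+2s$ on $\partial D$, the function $\varphi(V)$ vanishes near $\partial D$. Integrating by parts, we obtain:
$$I:=\int_D\varphi(V)\det\nabla^2f=\int_D\varphi(V)Y-\nabla(\varphi\circ V)\cdot Z,\qquad|I|\leq\frac{7\eta A}s .$$
For the same reason the degree formula applies, with the integer $N=\deg(V,D,0)$:
\begin{equation}\label{df}
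I+t^2\int_D\varphi(V)=\int_D\varphi(V)\det\nabla V=N\int_{\R^2}\varphi .
\end{equation}

It suffices to show that $|\Sigma(\sigma)\cap D|\leq|I|/t^2$. If $|I|>\pi s^2/2$, this holds because $|I|/t^2>2\pi\tau^2$. Otherwise, the left hand side of (\ref{df}) is at most $\frac34\pi s^2$ in absolute value, while $\int\varphi\geq\pi s^2$. Hence $N=0$, and $t^2|\Sigma(\sigma)\cap D|\leq t^2\int_D\varphi(V)=-I$.
\end{proof}

The second lemma says that a set which crosses an annulus acquires area there, after a small increase of $\sigma$.

\begin{lemma}\label{circ}
Let $0<s\leq1$ and $B(x_0,2\varrho)\subset U$. If $\partial B(x_0,\tau)$ meets $\Sigma(\sigma)$ for every $\tau\in(\varrho,2\varrho)$, then:
$$|\Sigma(\sigma+s)\cap B(x_0,2\varrho)|\geq\frac{s^2}{16A^2}(2\varrho)^2 .$$
\end{lemma}
\begin{proof}
The radii $\tau\in(\varrho,2\varrho)$ for which $\int_{\partial B(x_0,\tau)}|\nabla^2f|^2\leq2A^2/\varrho$ form a set of measure at least $\varrho/2$. On each such circle, take an arc of length $s^2\varrho/(2A^2)$ starting at a point of $\Sigma(\sigma)$. By the Cauchy-Schwarz inequality, $\nabla f$ varies by at most $s$ along the arc, which therefore lies in $\Sigma(\sigma+s)$. The claim follows by integrating in $\tau$.
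\end{proof}

\begin{proposition}\label{image}
Assume (\ref{hyp}) and let:
$$s=\big(2000\,d^{-2}\eta A^3\big)^{1/5},\qquad\bar\sigma=8s\log(1/\ell).$$
If $\bar\sigma\leq1$, then $|\nabla f(B_R)|\leq CA\bar\sigma$, where $C$ depends only on $d$.
\end{proposition}
\begin{proof}
{\bf 1.} Since $\ell<1/4$, we have $s\leq1$ and hence $\eta\leq s^5\leq s$. Put $\alpha=s^2/(16A^2)$. The choice of $s$ ensures that:
\begin{equation}\label{choice}
28\,\eta As^{-3}<\alpha d^2/4 .
\end{equation}
Let $\varrho_j=2^j\ell$ and $\sigma_j=(4j+1)s$. Let $J\geq0$ be the integer with $d/2<\varrho_J\leq d$. Then $J+1\leq2\log(1/\ell)$, so $\sigma_J+3s\leq\bar\sigma$.

\medskip

{\bf 2.} Fix $x_0\in B_R$ and take $q=\nabla f(x_0)$. We claim that:
\begin{equation}\label{ind}
|\Sigma(\sigma_j)\cap B(x_0,\varrho_j)|\geq\alpha\varrho_j^2\qquad\forall j=0,\ldots,J .
\end{equation}
For $j=0$ this holds because $|\nabla f-q|\leq\eta\leq s$ in $B(x_0,\ell)$.

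Assume (\ref{ind}) for some $j<J$, and let $\tau\in(\varrho_j,2\varrho_j)$. Then $|\Sigma(\sigma_j)\cap B(x_0,\tau)|\geq\alpha\tau^2/4$. By (\ref{choice}) and Lemma \ref{deg}, the circle $\partial B(x_0,\tau)$ must meet $\Sigma(\sigma_j+3s)$. Lemma \ref{circ} now gives (\ref{ind}) for $j+1$.

\medskip

{\bf 3.} Choose $\tau\in(R+d,R+2d)$, independently of $x_0$, so that $\int_{\partial B_\tau}|\nabla^2f|^2\leq A^2/d$. The curve $\Gamma=\nabla f(\partial B_\tau)$ has length at most $CA$. Since $B(x_0,\varrho_J)\subset B_\tau$ and $\tau<1$, (\ref{ind}) implies:
$$|\Sigma(\sigma_J)\cap B_\tau|\geq\alpha d^2\tau^2/4 .$$
By (\ref{choice}) and Lemma \ref{deg} again, $\partial B_\tau$ meets $\Sigma(\sigma_J+3s)$. Hence $\dist(\nabla f(x_0),\Gamma)\leq\bar\sigma$.

As $x_0\in B_R$ was arbitrary, $\nabla f(B_R)$ is covered by at most $CA/\bar\sigma$ closed discs of radius $2\bar\sigma$ centered on $\Gamma$.
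\end{proof}

\section{Proof of Theorems \ref{main} and \ref{vk}}

\noindent{\bf Proof of Theorem \ref{main} (i).} Suppose that, for some $\ell\in[h/\theta,c_0/K]$:
\begin{equation}\label{contra}
\omega(x):=\osc(\nabla y,B(x,\ell))\leq\theta\qquad\forall x\in\bar U .
\end{equation}
These discs lie in $\Omega'$ because $\ell\leq d$, and only the values of $y$ on them will be used. We shall reach a contradiction when $c_0$ is small. The constants $C$ below do not depend on $c_0$.

\medskip

{\bf 1.} Let $\rho\in\mathcal C_c^\infty(B_1)$ be a nonnegative radial mollifier, and denote by the subscript $\ell$ the convolution with $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$. Set $u=y_\ell$ and $g=(\nabla u)^T\nabla u$ on $\bar U$. Then $g=\Id+G_\ell-P$, where:
$$P(x)=\int\rho_\ell(x-x')\big(\nabla y(x')-\nabla u(x)\big)^T\big(\nabla y(x')-\nabla u(x)\big)\,\mathrm dx' .$$
When $P$ is differentiated, only the derivative of $\rho_\ell$ contributes, because $\nabla y(x')-\nabla u(x)$ has zero mean against $\rho_\ell(x-x')$. Subtracting the average of $\nabla y$ over $B(x,\ell)$ in these convolutions, we find:
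$$\ell|\nabla^2u|\leq C\omega,\qquad|P|+\ell|\nabla P|\leq C\omega^2\leq C\theta\omega .$$
By (\ref{poin}) and Fubini's theorem, $\|\omega\|_{L^2(U)}\leq C\ell K$. Since $\|G\|_{L^2}\leq Kh$, we also have:
$$\|G_\ell\|_{L^\infty(U)}+\|\nabla G_\ell\|_{L^2(U)}\leq CKh/\ell\leq CK\theta .$$
Altogether:
\begin{equation}\label{moll}
\begin{gathered}
\|g-\Id\|_{L^\infty(U)}+\|\nabla g\|_{L^2(U)}+\ell\|\nabla^2u\|_{L^\infty(U)}\leq CK\theta,\\
\|\nabla^2u\|_{L^2(U)}\leq K .
\end{gathered}
\end{equation}
As $K\theta\leq c_0$, we may assume that $|g-\Id|\leq1/2$. Thus $u$ is an immersion, and its unit normal $\vec n$ satisfies $|\nabla\vec n|\leq C|\nabla^2u|$.

\medskip

{\bf 2.} Let $(a,b)=(e_3,0)$ in Case 1 and $(a,b)=(0,1)$ in Case 2. Define:
$$f=a\cdot u+\frac b2\big(|x|^2-|u|^2\big),\qquad z=a-bu .$$
In Case 2 we have $|u|\leq r$ by convexity. Hence in both cases $|z|\leq1$, $|\nabla z|\leq C$, and:
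\begin{equation}\label{hess}
\partial_{ij}f=b(\delta_{ij}-g_{ij})+z\cdot\partial_{ij}u .
\end{equation}
Write $\partial_{ij}u=\Pi_{ij}\vec n+\Gamma_{ij}^k\partial_ku$. The Christoffel symbols satisfy $|\Gamma^k_{ij}|\leq C|\nabla g|\leq C|\nabla^2u|$. With $m=|g-\Id|+|\nabla g|$, we get:
\begin{equation}\label{split}
\nabla^2f=(z\cdot\vec n)\Pi+\mathcal O(m).
\end{equation}
Direct differentiation gives the identity:
$$\partial_{11}u\cdot\partial_{22}u-|\partial_{12}u|^2=\dv X,\qquad X=\Big(\partial_2g_{12}-\frac12\partial_1g_{22},\,-\frac12\partial_2g_{11}\Big).$$
Its left hand side equals $\det\Pi+\mathcal O(|\nabla g|^2)$. Let $\lambda=(z\cdot\vec n)^2$, so that $0\leq\lambda\leq1$ and $|\nabla\lambda|\leq C(1+|\nabla^2u|)$. Taking the determinant in (\ref{split}), we obtain:
$$\det\nabla^2f=\dv Z+Y,\qquad Z=\lambda X,\qquad|Y|\leq C(1+|\nabla^2u|)\,m .$$
By (\ref{moll}) and (\ref{hess}), all the conditions in (\ref{hyp}) hold with $A=CK$ and $\eta=CK\theta$.

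\medskip

{\bf 3.} Since $\ell\geq h$, the number $\bar\sigma$ in Proposition \ref{image} satisfies:
$$\bar\sigma\leq CL(K^4\theta)^{1/5}=Cc_0^{1/5}/K .$$
For small $c_0$ the proposition applies, and yields:
\begin{equation}\label{small}
|\nabla f(B_R)|\leq Cc_0^{1/5}.
\end{equation}

{\bf 4.} We now check that:
\begin{equation}\label{cap}
f\geq f(0)+\delta/2\qquad\mbox{on }\partial B_R .
\end{equation}
In Case 2 we have $f(0)\leq0$, and $f\geq(R^2-r^2)/2=\delta$ on $\partial B_R$. In Case 1, the embedding $W^{2,2}\subset\mathcal C^0$ shows that on each disc $B(x,\ell)$ the map $y$ is within $C\ell K$ of an affine map. Mollification preserves affine maps, so $|u-y|\leq C\ell K\leq Cc_0\leq\delta/4$, and (\ref{cap}) follows.

If $|q|<\delta/2$, then by (\ref{cap}) and $R<1$ the function $f(x)-q\cdot x$ attains its minimum over $\bar B_R$ at an interior point. Hence $B_{\delta/2}\subset\nabla f(B_R)$. For small $c_0$ this contradicts (\ref{small}). \hfill$\square$

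\bigskip

\noindent{\bf Proof of Theorem \ref{vk}.} Let $e=\mathrm{sym}\nabla w+\frac12\nabla v\otimes\nabla v$. Both directions $\pm(2w,v)$ are admissible, so:
$$F\delta=4\int_\Omega|e|^2+2h^2\int_\Omega|\nabla^2v|^2\geq2\,\mathcal I_h(w,v).$$
Replacing $(w,v,h)$ by $(w/\delta^2,v/\delta,h/\delta)$ divides the energy by $\delta^4$. We may thus assume that $v(0)=-1$ and $\mathcal I_h(w,v)\leq K^2h^2$.

Let $\ell=h/\theta$, and suppose that (\ref{contra}) holds with $v$ in place of $y$. Put $f=v_\ell$ and:
$$\hat e=\mathrm{sym}\nabla w_\ell+\frac12\nabla f\otimes\nabla f=e_\ell-\frac12P,$$
where $P$ is defined as in step 1 with $v$ in place of $y$. The estimates of that step give:
$$\|\nabla\hat e\|_{L^2(U)}+\ell\|\nabla^2f\|_{L^\infty(U)}\leq CK\theta,\qquad\|\nabla^2f\|_{L^2(U)}\leq K .$$
Moreover:
$$\det\nabla^2f=2\partial_{12}\hat e_{12}-\partial_{11}\hat e_{22}-\partial_{22}\hat e_{11}.$$
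Hence (\ref{hyp}) holds with $Y=0$, $A=K$ and $\eta=CK\theta$. Steps 3 and 4, as in Case 1 with $\delta=1$, give a contradiction. This proves (i) after undoing the scaling, and (ii) follows from (\ref{poin}). \hfill$\square$

\end{document}
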